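# Holomorphic maps from horospherical varieties onto projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lazarsfeld proved that a projective manifold which is an image of $\mathbb P^n$ is a projective space. Hwang and Mok, and then Lau, determined the smooth images of $G/Q$ for $G$ simple. Occhetta and Wiśniewski conjectured that smooth images of toric varieties are toric. Flag varieties and toric varieties are the two extreme cases of horospherical varieties, and we solve the problem for this whole class: every projective manifold which is an image of a complete horospherical variety is horospherical. The map is not assumed to be equivariant, and the group acting on the source need not act on the target. The main step is to construct torus actions on the target. We obtain them as traces of vector fields on the source, twisted by one weight component of the Jacobian.

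## 1. Main statement

(1.1) We work over $\mathbb C$. Let $G$ be a connected reductive group. A normal $G$-variety $Y$ is *horospherical* if it has an open orbit $Y^\circ=G/H$ where $H$ contains a maximal unipotent subgroup. Then $P=N_G(H)$ is parabolic, $T=P/H$ is a torus, and $Y^\circ\to M=G/P$ is a principal $T$-bundle [Pa]. Besides flag varieties and toric varieties, examples include homogeneous toric bundles, projective cones over flag varieties and odd symplectic Grassmannians.

Lazarsfeld [La] answered a question of Remmert and Van de Ven by showing that smooth images of $\mathbb P^n$ are projective spaces. Hwang and Mok [HM1], [HM2] treated rational homogeneous sources of Picard number 1. Lau [L] removed the condition on the Picard number for $G$ simple, and announced a treatment of semisimple $G$. For toric sources, Occhetta and Wiśniewski [OW] settled the case of a target of Picard number 1. Their general conjecture is related to Frobenius liftability in [AWZ]. Recently Liu [Li] proved that finite normal images of smooth germs are quotient singularities. This offers a route to toric sources through their Cox rings, which are polynomial. The Cox ring of a horospherical variety is usually singular, and we do not use [Li].

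**Main Theorem.** *Let $Y$ be a complete horospherical $G$-variety, with $P$ and $T$ as above, and let $f:Y\to X$ be a surjective morphism onto a projective manifold. Then $X$ is horospherical. More precisely, a dense open subset $X^\circ\subset X$ is a principal bundle, under a torus $T_0$ with $\dim T_0\le\dim T$, over*
$$Z=\mathbb P^{k_1}\times\dots\times\mathbb P^{k_s}\times G/P',\qquad s\ge 0,\quad P'\supset P.$$
*The group $SL_{k_1+1}\times\dots\times SL_{k_s+1}\times G^{sc}\times T_0$ acts on $X$ with open orbit $X^\circ$, where $G^{sc}$ is the simply connected cover of $[G,G]$.*

The extreme cases $P=G$ and $T=1$ read as follows.

**Corollary 1.** *A projective manifold which is an image of a complete toric variety is toric.*

**Corollary 2.** *For any semisimple $G$, a projective manifold which is an image of $G/P$ is a product of projective spaces and a flag variety $G/P'$ with $P'\supset P$.*

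Smoothness of $X$ is needed. The Cayley cubic surface has finite automorphism group, and it is the quotient of the toric del Pezzo surface of degree 6 by the inversion of the torus.

(1.2) Suppose $f$ is finite. Call a valuation of $\mathbb C(X)$ *stable* if all its extensions to $\mathbb C(Y)$ are $G$-invariant. The proof has three parts.

In Section 3 we show that a stable valuation forces a $\mathbb C^*$-action on $X$. The ordinary trace of a vector field on $Y$ does not suffice. For $f:\mathbb P^1\to\mathbb P^1$, $x=z+z^{-1}$, the trace of $z\partial_z$ is zero. However, let $J$ be the Jacobian of $f$ and $J_0$ one of its $T$-weight components. Then the trace of $(J_0/J)\,v$ is holomorphic on $X$ for every vector field $v$ on $Y$. In the example it is $\pm x\partial_x$ for $v=z\partial_z$. By repeating this construction and degenerating $f$, we reach a map which is equivariant for a torus $T_0$, and whose stable valuations all come from $T_0$.

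In Section 4 we show that a target without nontrivial stable valuations is homogeneous. In Section 5 we prove that the quotient of $X$ by $T_0$ is a manifold, so that Section 4 applies to it.

Section 4 builds on the method of Hwang and Mok. The observation that a multivalued vector field makes the variety of minimal rational tangents a cone is taken from [HM2] and [Hw2]. The study of deformations of $f$ through such fields goes back to these papers and to [HKP]. The degeneration in Section 3 is the standard Rees algebra construction.

(1.3) We first reduce to finite maps. The normalized graph of $Y\dashrightarrow M$ has the form $Y^\circ\times^TF$ with $F$ a complete toric variety. Replacing $F$ by a smooth projective toric model, we obtain a smooth projective variety $\tilde Y=Y^\circ\times^TF$ dominating $Y$, with projection $p:\tilde Y\to M$. The group $G\times T$ acts on $\tilde Y$, and we rename it $G$. Consider the following condition.

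$(*)$ *$Y$ is a normal projective variety on which $G$ acts with an open orbit $Y^\circ$, the torus $T$ is central in $G$, and $M=Y^\circ/T$ is a flag variety of $G$.*

This condition passes to normal projective equivariant images of $Y$, even under rational maps. For any such variety we divide by the kernel of the action, so that $Y^\circ\to M$ is a principal $T$-bundle. By Blanchard's lemma, a connected group acting on a projective variety acts on the Stein factorization of any morphism from it. So **from now on $Y$ satisfies $(*)$ and $f:Y\to X$ is finite of degree $d$.**

Let $\partial$ be the relative toric boundary of $\tilde Y$, so that $-K_{\tilde Y}=\partial-p^*K_M$. Let $A$ be an effective $p$-ample divisor with support $\partial$. For small $\varepsilon>0$ the pair $(\tilde Y,\partial-\varepsilon A)$ is klt log Fano. Images of klt log Fano pairs are of Fano type [FG, Corollary 5.2]. Hence $X$ has the following properties.

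- It is a Mori dream space [BCHM], it is simply connected, and $H^1(X,\mathcal O_X)=0$.
- $-K_X$ is big, and $(X,\Delta)$ is klt for some effective $\Delta\sim_{\mathbb Q}-K_X$.

Fix a very ample line bundle $L$ on $X$ such that $f^*L$ is $G$-linearized, and put
$$R=\bigoplus_m H^0(X,L^m)\ \subset\ S=\bigoplus_m H^0(Y,f^*L^m).$$
Let $W\to X$ be the Galois closure of $f$, with group $\Gamma$. Since $X$ is smooth and simply connected, $\Gamma$ is generated by the inertia groups of the prime divisors of $W$.

Each $v\in\mathfrak g$ is a derivation of $\mathbb C(Y)$, and extends uniquely to $\mathbb C(W)$. Put $v^\sigma=\sigma v\sigma^{-1}$ for $\sigma\in\Gamma$. If $v$ is fixed by $\Gamma$, it preserves $\mathcal O_X=f_*\mathcal O_Y\cap\mathbb C(X)$, and we say that $v$ *descends*. The resulting vector field on $X$ lifts to $L$, so $v$ preserves $R$. Consequently a connected subgroup of $G$ whose Lie algebra descends acts on $X$, and $f$ is equivariant for it.

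## 2. Stable valuations

(2.1) By a valuation we mean a positive rational multiple of a divisorial valuation, or the trivial valuation. An extension of a valuation is normalized so that it restricts to the given one.

Let $\mathfrak t_{\mathbb Q}$ be the space of rational cocharacters of $T$. The field $\mathbb C(Y)$ is generated by $T$-eigenfunctions. Each $\lambda\in\mathfrak t_{\mathbb Q}$ defines a vector field $v_\lambda$ and a valuation, again written $\lambda$, by
$$v_\lambda h_m=\langle\lambda,m\rangle h_m,\qquad \lambda\Big(\sum_m h_m\Big)=\min\{\langle\lambda,m\rangle: h_m\ne0\},$$
where $h_m$ has weight $m$. These are exactly the $G$-invariant valuations. Indeed, a $G$-invariant valuation is trivial on $\mathbb C(M)$, because $M$ is projective and homogeneous, and it is $T$-invariant.

A valuation $\nu$ of $\mathbb C(X)$ is *stable* if all its extensions to $\mathbb C(Y)$ are $G$-invariant.

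(2.2) We say that a derivation $v$ *preserves* a valuation $\mu$ if $\mu(vh)\ge\mu(h)$ for all $h$. For $\mu=\operatorname{ord}_E$, this means that $v$ is regular and tangent to $E$ at its generic point. Thus $\mu$ is $G$-invariant if and only if $\mathfrak g$ preserves it.

In characteristic zero, a basis of logarithmic 1-forms at the generic point of a divisor remains a basis in any finite field extension. Hence it suffices to check $\mu(vh)\ge\mu(h)$ on a subfield of finite index.

**Lemma 3.**

1. *A valuation $\nu$ is stable if and only if $\mu(vg)\ge\nu(g)$ for all extensions $\mu$ of $\nu$, all $v\in\mathfrak g$ and all $g\in\mathbb C(X)$.*
2. *Let $\Lambda\subsetneq X$ be an irreducible subvariety with ideal $I$. If $v(I)\subset I\mathcal O_Y$ over a general point of $\Lambda$ for all $v\in\mathfrak g$, then $\operatorname{ord}_\Lambda$ is stable.*
3. *Let $T'\subset T$ be a subtorus, possibly trivial, for which $f$ is equivariant. Let $A$ be a $T'$-linearized line bundle on $X$, some power of which has a nonzero invariant section. For $m$ sufficiently divisible, the base locus of $H^0(X,A^m)^{T'}$ is a union of centers of nontrivial stable valuations.*

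*Proof.* Statement (1) follows from the preceding remarks. In (2) we have $v(I^m)\subset I^m\mathcal O_Y$ for all $m$, so (1) applies.

For (3), choose $m$ such that $\bigoplus_jH^0(X,A^{jm})^{T'}$ is generated in degree $j=1$. Let $\mathfrak b$ and $\mathfrak a$ be the base ideals of $H^0(X,A^m)^{T'}$ and $H^0(Y,f^*A^m)^{T'}$. The ideal $\mathfrak a$ is $G$-invariant, since $T'$ is central. The $j$-th coefficient of the characteristic polynomial of a section in $H^0(Y,f^*A^m)^{T'}$ lies in $H^0(X,A^{jm})^{T'}$. Hence $\mathfrak a$ and $\mathfrak b\mathcal O_Y$ have the same integral closure.

The normalized blow-up of $\mathfrak a$ is therefore a $G$-variety, finite over the normalized blow-up of $\mathfrak b$. The divisors on which $\mathfrak a$ vanishes are $G$-invariant. So the Rees valuations of $\mathfrak b$ are stable, and their centers cover the zero set of $\mathfrak b$. $\square$

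## 3. The Jacobian and torus actions on the target

(3.1) Let $s$ be a nonzero rational section of $\omega^{-q}$, where $\omega$ is the canonical bundle of a model of a function field. For $\mu=c\operatorname{ord}_E$, put
$$w_\mu(s)=c\,(\operatorname{ord}_Es-q),$$
computed on a model containing $E$. Put $w_\mu=0$ for trivial $\mu$. Thus $-w_\mu(s)/q$ is the log discrepancy of $\mu$ for the boundary $\frac1q\operatorname{div}s$. We have $w_\mu(hs)=\mu(h)+w_\mu(s)$ for rational functions $h$. By the Hurwitz formula, $w$ is unchanged under finite field extensions.

Let $J$ be the Jacobian of $f$. It is a section of the reflexive sheaf $\mathcal R=\omega_Y\otimes f^*\omega_X^{-1}$. A section $s$ of $f^*\omega_X^{-q}$ corresponds to the rational section $s/J^q$ of $\omega_Y^{-q}$, and we define $w_\mu(s)$ through this identification. Its norm is a section of $\omega_X^{-qd}$, and
$$w_\nu(\operatorname{Nm}s)=\sum_{\mu|\nu}d_\mu\, w_\mu(s),\tag{1}$$
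where the $d_\mu>0$ are the local degrees.

Choose $\delta_M\in H^0(M,\omega_M^{-2})$ with smooth divisor, and a basis $v_1,\dots,v_r$ of $\mathfrak t$. Then
$$\delta=p^*\delta_M\otimes(v_1\wedge\dots\wedge v_r)^{2}$$
is a $T$-invariant section of $\omega_{\tilde Y}^{-2}$, hence of $\omega_Y^{-2}$. The divisor $\frac12\operatorname{div}\delta=\partial+\frac12p^*\operatorname{div}\delta_M$ has simple normal crossings. Therefore $w_\mu(\delta)\le0$, with equality exactly when $\mu$ is $G$-invariant. Put
$$\beta=\operatorname{Nm}(J^2\delta)\in H^0(X,\omega_X^{-2d}).$$
By (1),
$$w_\nu(\beta)\le 0,\quad\text{with equality if and only if $\nu$ is stable.}\tag{2}$$

(3.2) Choose a $T$-linearization of $f^*\omega_X^{-1}$, and hence of $\mathcal R$. Decompose $J=\sum J_\chi$ into weight vectors. The functions $J_\chi/J$ lie in the inverse different of $f$, so
$$\operatorname{Tr}\big((J_\chi/J)\,\mathcal O_Y\big)\subset\mathcal O_X .$$
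In particular the traces $\operatorname{Tr}(J_\chi/J)$ are constants. Their sum is $d$, so one of them is nonzero. Twisting the linearization by a character, we may assume that this happens for $\chi=0$. Let $\varphi$ be the constant multiple of $J_0/J$ with $\operatorname{Tr}\varphi=1$.

For a nonzero section $s$ of a $T$-linearized sheaf on $Y$, let $h_s(\lambda)$ be the minimum of $\lambda\in\mathfrak t_{\mathbb R}$ on the weights occurring in $s$. This function is concave and rational piecewise linear. Sections on $X$ are identified with their pull-backs. Comparing with $\delta$, we find for rational $\lambda$ and $s\in H^0(Y,f^*\omega_X^{-q})$ that
$$w_\lambda(s)=h_s(\lambda)-q\,h_J(\lambda),\qquad \lambda(\varphi)=-h_J(\lambda)\ge0 .\tag{3}$$
By (2) and (3),
$$h_\beta\le 2d\,h_J\le0,$$
and for rational $\lambda$ the first inequality is an equality exactly when $\lambda|_X$ is stable. Define the rational polyhedral cone and the linear space
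$$\Sigma=\{\lambda\in\mathfrak t_{\mathbb R}:h_\beta(\lambda)\ge 0\},\qquad \mathfrak l=\Sigma\cap(-\Sigma).$$
Both $h_\beta$ and $h_J$ vanish on $\Sigma$.

**Lemma 4.** *A rational $\lambda$ lies in $\Sigma$ if and only if $\lambda|_X$ is stable and $\lambda(\varphi)=0$. Every stable valuation has an extension in $\Sigma$.*

*Proof.* The first statement follows from the inequalities above. If $\nu$ is stable and $\mu(\varphi)>0$ for all its extensions $\mu$, then $\nu(\operatorname{Tr}\varphi)>0$. This contradicts $\operatorname{Tr}\varphi=1$. $\square$

Let $T_0\subset T$ be the subtorus whose real cocharacter space is $\mathfrak l$.

**Proposition 5.** *$T_0$ is the largest subtorus of $T$ whose Lie algebra descends to $X$.*

*Proof.* If $v_\lambda$ descends, then $\operatorname{div}f^*\beta$ is invariant under $\lambda$. So $h_\beta$ is linear on $\mathbb R\lambda$. Being nonpositive, it vanishes there, and $\lambda\in\mathfrak l$.

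Conversely, let $\lambda\in\mathfrak l$ be integral, and put $v=v_\lambda$. Then $f^*\beta$ is an eigensection for $\lambda$. It is divisible by $J$, so $f$ is étale over $U=X\setminus\operatorname{div}\beta$, and $f^{-1}(U)$ is invariant under $\lambda$. After replacing $\lambda$ by a multiple, the action lifts to the preimage $W_U\subset W$ of $U$. Thus each conjugate $v^\sigma$ generates a $\mathbb C^*$-action on $W_U$.

We claim that these actions commute. Let $\mu_\pm$ be the valuations of $\mathbb C(W)$ given by the lowest weight for the actions generated by $\pm v$. They extend $\pm\lambda$, whose restrictions to $X$ are stable. Hence all Galois conjugates of $\mu_\pm$ restrict to $G$-invariant valuations of $\mathbb C(Y)$, and are preserved by $v$. Equivalently, $v^\sigma$ preserves $\mu_+$ and $\mu_-$.

The regular vector field $v^\sigma$ on $W_U$ is a finite sum of weight components for the action generated by $v$. Since it preserves $\mu_+$, it has no component of negative weight. Since it preserves $\mu_-$, it has none of positive weight. So $[v,v^\sigma]=0$, which proves the claim. The $v^\sigma$ therefore generate a torus action on $W_U$, and $\mathbb C(W)$ is generated by their common eigenfunctions.

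Now let $\sigma\neq1$ lie in the inertia group of a prime divisor $D\subset W$. The image of $D$ in $Y$ is a component of $\operatorname{div}f^*\beta$, so $v$ preserves $\operatorname{ord}_D$. The graded ring of this valuation is $\mathbb C(D)[\tau^{\pm1}]$. On it, $v$ acts as a derivation of degree zero, while $\sigma$ fixes $\mathbb C(D)$ and multiplies $\tau$ by a root of unity. These two operations commute. Thus $u=v^\sigma-v$ satisfies
$$\operatorname{ord}_D(uh)>\operatorname{ord}_D(h)\quad\text{for all }h\ne0.$$
Applied to the common eigenfunctions, this shows that all eigenvalues of $u$ vanish. So $u=0$. As the inertia groups generate $\Gamma$, the field $v$ descends. $\square$

For rational $l\in\mathfrak l$, the valuation $l|_X$ has $l$ as its only extension. Indeed, any extension is $G$-invariant and is trivial on $\mathbb C(Y)^{T_0}$, which is algebraic over $\mathbb C(X)^{T_0}$. So it lies in $\mathfrak l$, and is determined by its values on the $T_0$-eigenfunctions of $X$.

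(3.3) In general a stable valuation may have several extensions in $\Sigma$. A maximum principle produces one for which this does not happen.

**Lemma 6.** *If $\Sigma\ne\mathfrak l$, there is a rational $\lambda\in\Sigma\setminus\mathfrak l$ which is the only extension of $\lambda|_X$ lying in $\Sigma$.*

*Proof.* Let $s$ be a nonzero section of $\omega_X^{-q}$. By (3), for rational $\lambda\in\Sigma$ we have $h_s(\lambda)=w_{\lambda|_X}(s)$. So on $\Sigma$ the concave function $h_s$ depends only on $\lambda|_X$. We use three kinds of sections.

First, choose $s_0$ such that $(X,\frac1q\operatorname{div}s_0)$ is klt. Then $h_{s_0}<0$ on $\Sigma\setminus\{0\}$. Hence
$$Q=\{\lambda\in\Sigma:h_{s_0}(\lambda)\ge-1\}$$
is a compact rational polytope.

Second, choose a rational $\lambda_0\in\Sigma\setminus\mathfrak l$, and a weight $m$ of $f^*\beta$ with $\langle\lambda_0,m\rangle>0$. Let $\beta_m$ be the corresponding component, and put $s_1=\operatorname{Nm}\beta_m$. If $\mu$ extends a stable valuation, then
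$$w_\mu(\beta_m)=\langle\mu,m\rangle-h_\beta(\mu)\ge0 .$$
This number is positive for $\mu=\lambda_0$, and zero for $\mu\in\mathfrak l$. By (1) and the remark after Proposition 5, $h_{s_1}(\lambda_0)>0$ and $h_{s_1}=0$ on $\mathfrak l$. So the set where $h_{s_1}$ attains its maximum on $Q$ is disjoint from $\mathfrak l$.

Third, choose eigenfunctions $t_1,\dots,t_r\in\mathbb C(Y)$ whose weights form a basis of the character lattice of $T$. Since $-K_X$ is big, every nonzero coefficient of their minimal polynomials over $\mathbb C(X)$ is a ratio of two pluri-anticanonical sections. Let $s_2,\dots,s_N$ be all the sections so obtained. The numbers $h_{s_2}(\lambda),\dots,h_{s_N}(\lambda)$ determine the Newton polygons of these polynomials for $\lambda|_X$. Hence they determine a rational $\lambda\in\Sigma$ up to finitely many possibilities.

Now maximize $h_{s_1}$ on $Q$, then $h_{s_2}$ on the set of maximizers, and so on. By concavity, each step gives a nonempty rational polytope. All of $h_{s_2},\dots,h_{s_N}$ are constant on the last polytope. So it has finitely many rational points, and is a single rational point $\lambda\notin\mathfrak l$. Any other extension of $\lambda|_X$ in $\Sigma$ would give the same values of all the $h_{s_i}$, and would lie in the last polytope too. $\square$

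**Proposition 7.** *If $\Sigma\ne\mathfrak l$, there is a finite surjective morphism $f':Y'\to X$ which is equivariant for a subtorus of $T$ of dimension greater than $\dim T_0$. Here $Y'$ satisfies $(*)$ and is the image of $Y$ under a generically finite $G$-equivariant rational map.*

*Proof.* Take $\lambda$ as in Lemma 6, scaled to be integral, and put $\nu=\lambda|_X$. Define
$$\xi(g)=\operatorname{Tr}\big(\varphi\cdot v_\lambda g\big),\qquad g\in\mathbb C(X).$$
This is a derivation, and it preserves $\mathcal O_X$ by (3.2). So it is a holomorphic vector field on $X$. It commutes with $T_0$, because $J$ is a $T_0$-eigensection and so $\varphi$ is $T_0$-invariant. We claim that
$$\nu\big(\xi g-\nu(g)\,g\big)>\nu(g)\qquad\text{for all }g\neq0 .\tag{4}$$
The left side is the value of $\nu$ on $\operatorname{Tr}\big(\varphi\,(v_\lambda g-\nu(g)g)\big)$. At the extension $\lambda$, the function $v_\lambda g-\nu(g)g$ has value greater than $\nu(g)$, and $\lambda(\varphi)=0$. At any other extension $\mu$, this function has value at least $\nu(g)$, and $\mu(\varphi)>0$ by Lemmas 4 and 6. This proves (4).

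By (4), $\xi$ vanishes along the center of $\nu$. A lift of $\xi$ to $L$ acts over this projective variety by a constant, which we normalize to be zero. Then (4) also holds for sections of $L^m$. So $\xi$ preserves the filtration $F^aR=\{s:\nu(s)\ge a\}$ and acts by the integer $a$ on $F^a/F^{a+1}$. It follows that $\xi$ is diagonalizable on $R$ and that its eigenspaces split the filtration. Thus $\xi$ generates a $\mathbb C^*$-action on $X$, and $\operatorname{gr}_\nu R\cong R$.

Let $F^aS$ consist of the sections on which every extension of $\nu$ takes a value at least $a$. This filtration is $G$-invariant, because $\nu$ is stable. Form the Rees algebras
$$\mathbf R=\bigoplus_{a\in\mathbb Z} F^aR\,t^{-a}\ \subset\ \mathbf S=\bigoplus_{a\in\mathbb Z}F^aS\,t^{-a}.$$
Here $\mathbf R\cong R[t]$. Characteristic polynomials show that $\mathbf S$ is integral over $\mathbf R$. Since its fraction field is finite over that of $\mathbf R$, it is a finite $\mathbf R$-module.

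The filtration of $S$ by the single valuation $\lambda$ is split by the $\lambda$-weights, so $\operatorname{gr}_\lambda S\cong S$ as $G$-algebras. Sending $st^{-a}$ to the class of $s$ in $\operatorname{gr}^a_\lambda S$ gives a $G$-equivariant homomorphism $\mathbf S\to S$. Its image $S'$ is finite over the image of $\mathbf R$, which is $\operatorname{gr}_\nu R\cong R$.

Let $Y'$ be the normalization of $\operatorname{Proj}S'$. It is finite over $X$, and the inclusion $S'\subset S$ gives the required rational map from $Y$. The embedding $R\to S'$ commutes with $T_0$ and carries the action generated by $\xi$ to that of $\lambda$, up to a shift of linearizations. So $Y'\to X$ is equivariant for the torus generated by $T_0$ and $\lambda$. $\square$

## 4. Minimal rational tangents and targets without stable valuations

In this section we prove the following.

**Proposition 8.** *If $X$ has no nontrivial stable valuation, then $X\cong\mathbb P^{k_1}\times\dots\times\mathbb P^{k_s}\times G/P'$ with $P'\supset P$.*

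(4.1) We argue by induction on $\dim X$. By Lemma 3(3), every effective divisor on $X$ is semiample. Hence the nef and effective cones of $X$ coincide. It follows that $X$ is Fano and that all its extremal contractions are of fiber type.

Suppose first that all of $\mathfrak g$ descends. Then $G$ acts on $X$, and by Lemma 3(2) a closed orbit must be all of $X$. The central torus $T$ acts trivially on this flag variety, so $X=G/P'$ with $P'\supset P$.

Otherwise there are $v\in\mathfrak g$, a prime divisor $D\subset W$, and an element $\sigma$ of its inertia group, such that
$$u=v^\sigma-v\neq0 .$$
We regard $u$ as a section of the pull-back of $T_X$ to $W$. It vanishes along $D$, since $\sigma$ fixes $D$ pointwise. Let $D_X$ be the image of $D$ in $X$. Choose an extremal ray $\rho$ with $D_X\cdot\rho>0$, and let $\pi:X\to X_1$ be its contraction. We will show that $X\cong X_1\times\mathbb P^k$.

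(4.2) We recall some facts on minimal rational curves. Let $\mathcal K$ be an irreducible covering family of rational curves whose members through a general point $x$ form a proper family. A general member $C$ is standard, that is,
$$T_X|_C\cong\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^q$$
on its normalization. The tangent directions of the members through $x$ form the variety of minimal rational tangents $\mathcal C_x\subset\mathbb P T_xX$, of dimension $p$. Its affine tangent space at the direction of $C$ is the fiber of $\mathcal O(2)\oplus\mathcal O(1)^p$ at $x$. The normalization of $\mathcal C_x$ is smooth [Ke], [HM2].

If $\mathcal C_x$ is a union of linear spaces, then $X$ is covered by an irreducible family of subvarieties with normalization $\mathbb P^{p+1}$, and the general members of $\mathcal K$ are the birational images of lines in them [Ar, §3], [Hw1, §2]. We call these subvarieties *leaves*.

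**Lemma 9.** *The general fiber of $\pi$ is a projective space $\mathbb P^k$.*

*Proof.* The general fiber is Fano. Let $\mathcal K$ be a covering family of rational curves contracted by $\pi$, of minimal degree among such families. Then (4.2) applies to $\mathcal K$.

*Step 1: $\mathcal C_x$ is a union of linear spaces.* A general $C\in\mathcal K$ meets $D_X$, so some component $C'$ of its preimage in $W$ meets $D$. These curves $C'$ cover $W$. Hence, for a general $w\in W$ over $x$, there is a component $N$ of $\mathcal C_x$ whose general point is tangent to a curve $C$ having such a lift $C'$ through $w$.

On $C'$, the projection of $u$ to the trivial summand $\mathcal O^q$ is constant. It vanishes at a point of $D$, so it is zero. Therefore the general tangent space of $N$ contains $[u(w)]$, and $N$ is a cone with this vertex.

Let $\tilde N$ be the smooth normalization of $N$, and suppose $p>0$. The lifts of the lines of the cone through some point $y\in\tilde N$ cover $\tilde N$. So a section of $\mathcal O_{\tilde N}(m)$ with multiplicity greater than $m$ at $y$ is zero. This gives $h^0(\mathcal O_{\tilde N}(m))\le\binom{m+p}{p}$, whence $\deg N=1$. Since $\mathcal K$ is irreducible, all components of $\mathcal C_x$ are linear.

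Put $k=p+1$. Let $b:\mathcal U\to B$ be the normalized universal family over the normalized closure of the family of leaves in the Chow variety. It is equidimensional, and the evaluation $e:\mathcal U\to X$ is generically finite. A line in a general fiber of $b$ has anticanonical degree $k+1$ both in $\mathcal U$ and in $X$. So $e$ is étale near the general fiber. Near a general point of $X$, the leaves form $\deg e$ distinct foliations. We call this collection the web.

*Step 2: the pull-back of the web to $Y$ is $G$-invariant.* Let $\Xi$ be a general fiber of $b$, and let $\Xi'$ be a component of $\Xi\times_XY$. For $g\in G$ near the identity, the map
$$\Xi'\to Y\xrightarrow{\ g\ }Y\to X$$
is a small deformation of $\Xi'\to\Xi\to X$. As $e$ is étale near $\Xi$, it lifts to $\mathcal U$. The image of the lift in $B$ is compact, connected and close to a point, so it is a point. Thus $g$ carries components of preimages of leaves to such components.

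By homogeneity, near *every* point of $Y^\circ$ the pulled-back web consists of $\deg e$ regular foliations with pairwise distinct tangent spaces.

*Step 3: $e$ is birational.* Suppose not. Since $X$ is simply connected, $e$ is ramified, with some index $a\ge2$, along a prime divisor $E\subset\mathcal U$ whose image $E_X$ is a divisor. By Step 1, $E$ does not dominate $B$. The valuation $\operatorname{ord}_{E_X}$ is not stable, so some prime divisor $E_Y\subset Y$ over $E_X$ meets $Y^\circ$.

Near a general point of $E$, the fibers of $b$ form a regular foliation. It has independent first integrals $z_1,\dots,z_j$ with $E=\{z_1=0\}$. It gives $a$ branches of the web, which are permuted cyclically by the monodromy around $E_X$.

By Step 2 these branches are single valued near a general point $y\in E_Y$. So $f$ has $a$ local lifts to $\mathcal U$ at $y$, and they agree on $E_Y$. For each lift, the pulled-back foliation has as first integrals a root of $z_1$ defining $E_Y$, together with $z_2,\dots,z_j$. Its tangent space at $y$ is therefore the subspace of $T_yE_Y$ cut out by $dz_2,\dots,dz_j$. This does not depend on the lift, contrary to Step 2.

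Thus $X\dashrightarrow B$ is a morphism near a general leaf, and that leaf is isomorphic to $\mathbb P^k$. The pull-back of a general hyperplane section of $B$ misses a general leaf, so it has degree zero on $\rho$. Hence a general fiber of $\pi$ lies in a leaf. The leaves are contracted by $\pi$, so they are its general fibers. $\square$

(4.3) The variety $X_1$ is $\mathbb Q$-factorial. A prime divisor of $X$ not dominating $X_1$ has degree zero on $\rho$, so it is the full preimage of a prime divisor of $X_1$. By [GHS], applied over a general curve in $X_1$, it occurs with multiplicity one in that preimage. We draw two conclusions.

- The morphism $\pi$ is smooth outside a subset of codimension 2 in $X$. In particular $\det T_\pi=-K_{X/X_1}$.
- The smooth locus of $X_1$ is simply connected, because its preimage is simply connected and $\pi$ has connected fibers.

**Lemma 10.** *The divisor $-K_{X/X_1}$ is semiample.*

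*Proof.* By (4.1) it suffices to show that some multiple is effective. Let $\mathcal A$ be the sheaf of first order differential operators on $L$ with symbol in $T_\pi$. It is an extension of $T_\pi$ by $\mathcal O_X$. On a general fiber $\mathbb P(V)$ of $\pi$ it restricts to $V\otimes\mathcal O(1)$, by the Euler sequence.

Consider a finite normal cover of $X$, and a section of the reflexive pull-back of $\mathcal A$. Call the section *balanced* if its trace is zero on each connected component of the preimage of a general fiber of $\pi$. Let $\mathcal F\subset\mathcal A$ be the saturated subsheaf spanned, at a general point, by the values of all balanced sections on all covers. We will prove that $\mathcal F=\mathcal A$. The norm of the determinant of $k+1$ independent balanced sections is then a nonzero section of a multiple of $\det\mathcal A=-K_{X/X_1}$.

Finitely many balanced sections span $\mathcal F$ generically. Let $\ell$ be a general line in a general fiber $\mathbb P(V)$. Then $\mathcal F|_\ell$ is a subbundle of $V\otimes\mathcal O(1)$ which is generically generated by sections on covers. So it has the form $\mathcal O(1)^i\oplus\mathcal O^j$.

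By Bertini's theorem, the preimage of $\ell$ in each component over $\mathbb P(V)$ is connected. The projection of a balanced section to $\mathcal O^j$ is therefore a constant of trace zero, so it vanishes. Hence $j=0$. The induced rational map from $\mathbb P(V)$ to a Grassmannian of $V$ has degree zero on lines, so it is constant. Thus
$$\mathcal F|_{\mathbb P(V)}=U\otimes\mathcal O(1)\quad\text{for a subspace }U\subset V .$$

Let $Y\to Y_1\to X_1$ be the Stein factorization of $\pi f$, and let $X'$ be the normalization of the main component of $X\times_{X_1}Y_1$. Then $G$ acts on $Y_1$, and $f$ factors through $X'$. By (4.3), the pull-back of $\mathcal A$ agrees in codimension one with the analogous sheaf for $X'\to Y_1$. Every cover of $X$ is dominated by a cover of $X'$. So the pull-back of $\mathcal F$ is obtained by applying the same definition to $X'\to Y_1$.

For $v\in\mathfrak g$, acting on $f^*L$, let $\bar v$ be its trace from $Y$ to $X'$ divided by the degree. It is a vector field on $X'$, with a lift to the pull-back of $L$, and it covers the field $v$ on $Y_1$. Its flow permutes the balanced sections, so it preserves the pull-back of $\mathcal F$. The difference $v-\bar v$ is a balanced section on $Y$, since the general fiber of $Y\to Y_1$ is connected.

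The divisor $D$ of (4.1) dominates $X_1$, so its inertia group fixes $\mathbb C(X')$. For the field $v$ chosen there, $\bar v^\sigma=\bar v$ but $v^\sigma\ne v$. Hence $v\ne\bar v$, and $U\neq0$.

Suppose that $U\ne V$. Let $\Lambda\subset X$ be the subvariety swept out by the linear spaces $\mathbb P(U)$, with ideal $I$. Over a general point of $\Lambda$ the map $X'\to X$ is étale, and every $\bar v$ preserves $I\mathcal O_{X'}$.

The field $v-\bar v$ lies in $\mathcal F$, so in homogeneous fiber coordinates it annihilates the linear forms $z$ vanishing on $U$. For a linear form $z_0$ not vanishing at the point considered, it therefore sends $z/z_0$ to a regular multiple of $z/z_0$. Hence $v(I)\subset I\mathcal O_Y$ for all $v\in\mathfrak g$. By Lemma 3(2), $\operatorname{ord}_\Lambda$ is stable, a contradiction. $\square$

*Proof of Proposition 8.* If $X_1$ is a point, Lemma 9 gives the result. Otherwise let $\psi:X\to X_2$ be the contraction defined by $-K_{X/X_1}$. It is finite on the fibers of $\pi$.

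Let $C\subset X_1$ be a general complete intersection curve. Then $X_C=\pi^{-1}(C)$ is smooth, and $-K_{X_C/C}$ is nef. The relative anticanonical divisor of a fibration from a projective manifold onto a curve is never nef and big [AD, Theorem 5.1]. So $\dim\psi(X_C)=k$. Two general points of $X_1$ lie on such a curve, so all general fibers of $\pi$ have the same image under $\psi$. Hence $\dim X_2=k$.

A general fiber $F'$ of $\psi$ is smooth and finite over $X_1$, and
$$K_{F'}=K_X|_{F'}\sim_{\mathbb Q}\pi^*K_{X_1}|_{F'}.$$
Thus $F'\to X_1$ is unramified in codimension one. By (4.3) it is an isomorphism. The finite map $(\pi,\psi):X\to X_1\times X_2$ therefore has degree one, and $X\cong X_1\times\mathbb P^k$.

It remains to check the induction hypothesis for $Y_1\to X_1$. Suppose that $\nu_1$ is a nontrivial stable valuation on $X_1$. With affine coordinates $z$ on $\mathbb P^k$, extend it to $X$ by
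$$\nu\Big(\sum a_Iz^I\Big)=\min\nu_1(a_I).$$
Let $\mu$ extend $\nu$ to $Y$, and let $v\in\mathfrak g$. Then $\mu(va_I)\ge\nu_1(a_I)$, because $\mu|_{Y_1}$ is $G$-invariant. Also $\mu(vz_i)\ge0$, because $z_i$ is regular at the generic point of the center of $\mu$. By Lemma 3(1), $\nu$ is stable, a contradiction. So the induction applies to $X_1$. $\square$

## 5. End of proof

(5.1) Apply Proposition 7 as long as $\Sigma\ne\mathfrak l$. The dimension of $T_0$ increases each time, and $\dim T$ does not change. So we may assume that $\Sigma=\mathfrak l$. By Proposition 5 and Lemma 4, $f$ is then $T_0$-equivariant, and

$(**)$ *every stable valuation is of the form $l|_X$ with $l\in\mathfrak l$ rational.*

If $T_0$ is trivial, Proposition 8 finishes the proof, so assume that it is not. When speaking of its action on $X$, we replace $T_0$ by its image in $\operatorname{Aut}X$, which is a quotient by a finite group. We linearize $L$ for this action.

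For $x\in X$, let $\Pi(x)$ be the convex hull of the weights of the eigensections of $L$ that do not vanish at $x$. Let $\Pi$ be its value at a general point, a polytope of dimension $\dim T_0$. Put
$$X^\circ=\{x\in X:\Pi(x)=\Pi\}.$$

If $x$ lies in the center of $l|_X$ with $l\ne0$, then $\Pi(x)$ lies in the proper face of $\Pi$ on which $l$ is minimal. Conversely, suppose $x\notin X^\circ$, and choose a rational $\chi\in\Pi\setminus\Pi(x)$. Then $x$ is a base point of the sections of $L^m$ of weight $m\chi$. By Lemma 3(3) and $(**)$, it lies in the center of some $l|_X$ with $l\neq0$. Therefore:

*$X\setminus X^\circ$ is the union of the centers of the nontrivial stable valuations.*

It follows that $X^\circ$ is the semistable locus for every rational $\chi$ in the interior of $\Pi$. Its points have finite stabilizers. So there is a projective geometric quotient $Z=X^\circ/T_0$.

For each vertex $a$ of $\Pi$, the quotient for the weight $a$ is the connected component $X_a=\{x:\Pi(x)=\{a\}\}$ of the fixed locus. The quotient map $q_a$ retracts the semistable locus for $a$ onto $X_a$, and this locus contains $X^\circ$.

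For each rational $\chi\in\Pi$, the twist of $L$ by $\chi$ descends to a $\mathbb Q$-line bundle $L_\chi$ on $Z$, which depends affinely on $\chi$. It is ample for interior $\chi$, and is pulled back from $X_a$ for $\chi=a$. Hence
$$Z\longrightarrow\prod_aX_a\quad\text{is finite.}\tag{5}$$

The corresponding quotients $Y_Z$ and $Y_a$ of $Y$ are normal projective $G$-varieties, because $T_0$ is central. They are finite over $Z$ and $X_a$ respectively.

**Lemma 11.** *The torus $T_0$ acts freely on $X^\circ$. In particular $Z$ is smooth.*

*Proof.* Suppose that $\gamma\ne1$ fixes a point of $X^\circ$. It has finite order. Let $\Lambda$ be the connected component of its fixed locus through that point. This is a smooth $T_0$-invariant proper subvariety. It meets every $X_a$, by taking limits, and so it contains every $X_a$. Thus $q_a$ maps $\Lambda\cap X^\circ$ dominantly to $X_a$. For a general $x\in\Lambda$, all the maps $Y_a\to X_a$ are therefore étale over $q_a(x)$.

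Let $\mathcal Q$ be the quotient of $T_{X^\circ}$ by the trivial subbundle spanned by the Lie algebra of $T_0$. By (5), the map
$$(dq_a)_a:\mathcal Q\longrightarrow\bigoplus_aq_a^*T_{X_a}$$
is generically injective.

Fix $v\in\mathfrak g$ and $y\in f^{-1}(x)$. The field $v$ acts on $Y_a$, and $Y_a\to X_a$ is étale at the image of $y$. So near $y$, the section $dq_a(df(v))$ is the pull-back of a germ of holomorphic vector field on $X_a$. By generic injectivity, the class of $df(v)$ in $f^*\mathcal Q$ is the pull-back of a meromorphic section $\eta$ of $\mathcal Q$ near $x$. This section is holomorphic, because its pull-back is. It is $\gamma$-invariant, because the maps $q_a$ are.

Lift $\eta$ to a $\gamma$-invariant vector field near $x$. Such a field is tangent to $\Lambda$, and so are the fields generated by $T_0$. Thus $df(v)$ is an $\mathcal O_{Y,y}$-linear combination of vector fields tangent to $\Lambda$. By Lemma 3(2), $\operatorname{ord}_\Lambda$ is stable. This is impossible, since its center meets $X^\circ$. $\square$

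**Lemma 12.** *The finite map $Y_Z\to Z$ has no nontrivial stable valuation.*

*Proof.* Suppose that $\nu_Z$ is one. Write $\mathbb C(X)=\mathbb C(Z)(t_1,\dots,t_j)$, where the $t_i$ are $T_0$-eigenfunctions whose weights form a basis. Extend $\nu_Z$ by
$$\nu\Big(\sum a_It^I\Big)=\min\nu_Z(a_I).$$
Let $\mu$ extend $\nu$ to $Y$. Its restriction to $\mathbb C(Y_Z)=\mathbb C(Y)^{T_0}$ is $G$-invariant, and in particular is trivial on $\mathbb C(M)$.

Write $t_i=h_ie_i$, where $h_i\in\mathbb C(Y_Z)$ and $e_i$ is a $T$-eigenfunction. For $v\in\mathfrak g$ we have $\mu(vh_i/h_i)\ge0$. Moreover $ve_i/e_i$ is $T$-invariant, so it lies in $\mathbb C(M)$. Hence $\mu(vt_i/t_i)\ge0$. We also have $\mu(va_I)\ge\nu_Z(a_I)$.

By Lemma 3(1), $\nu$ is stable. It is nontrivial on $\mathbb C(Z)$, which contradicts $(**)$. $\square$

(5.2) *Proof of the Main Theorem.* The variety $Y_Z$ satisfies $(*)$. By Lemmas 11 and 12 and Proposition 8,
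$$Z\cong\mathbb P^{k_1}\times\dots\times\mathbb P^{k_s}\times G/P',\qquad P'\supset P,$$
and $X^\circ\to Z$ is a principal $T_0$-bundle.

The simply connected semisimple group $G_1=\prod SL_{k_i+1}\times G^{sc}$ acts transitively on $Z$. Every line bundle on $Z$ is $G_1$-linearizable, so the action lifts to $X^\circ$ and commutes with $T_0$.

A vector field of $G_1$ sends each $T_0$-eigenfunction to one of the same weight, or to zero. So it preserves all the valuations $l|_X$. By (5.1), each divisorial component of $X\setminus X^\circ$ is the center of such a valuation. Hence the field is regular at the generic point of each such component, and extends to $X$.

Therefore $G_1\times T_0$ acts on $X$ with open orbit $X^\circ$. A maximal unipotent subgroup of $G_1$ fixes a point of $Z$. It acts on the fiber over that point through a homomorphism to $T_0$, hence trivially. So $X$ is horospherical. $\square$

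Corollary 2 is the case where $T$, and hence $T_0$, is trivial. For Corollary 1, $G/P'$ is a point. A maximal torus of $G_1\times T_0$ then has a dense orbit in $X$, so $X$ is toric.

## Remark

It is natural to ask whether every smooth image of a spherical variety is spherical. We do not prove this. The construction in Section 3 uses the fact that every $G$-invariant valuation of a horospherical variety comes from a central one-parameter subgroup. For a general spherical variety this fails, and a stable valuation need not give a $\mathbb C^*$-action on the target. The conic in $\mathbb P^2$, for the identity map and $G=SO_3$, is an example.
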